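\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bell}{\boldsymbol\ell}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\HJ}{H\!J}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\tr}{tr}

\title{Quasipolynomial Bounds for Three Letters in the Hales--Jewett Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hales--Jewett number $\HJ(m,r)$ is the least $n$ for which every $r$--colouring of $[m]^n$ has a monochromatic combinatorial line. For three letters, the known lower bound is quasipolynomial in $r$ and the known upper bound is doubly exponential. We prove that $\HJ(3,r)\le\exp((\log r)^{O(1)})$. In fact, every subset of $[3]^n$ without a combinatorial line has density at most $\exp(-(\log n)^{\Omega(1)})$. Both bounds are optimal up to the power of the logarithm. We deduce that $\HJ(4,r)$ is at most triply exponential in $r$.
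\end{abstract}

\section{Introduction}

The elements of $[m]^n$ are called \emph{words}. A \emph{combinatorial line} is a word $\bell$ over $[m]\cup\{\star\}$ in which $\star$ occurs. We identify it with the set $\{\bell[1],\dots,\bell[m]\}$, where $\bell[i]$ has the letter $i$ in place of every $\star$.

\begin{theorem}[Hales--Jewett~\cite{HJ}]
Given $m$ and $r$, every $r$--colouring of $[m]^n$ has a monochromatic combinatorial line once $n$ is sufficiently large.
\end{theorem}

Write $\HJ(m,r)$ for the least such $n$. Shelah~\cite{Sh} showed that this function is primitive recursive, but its growth is poorly understood even for three letters. At the end of their study of the interval structure of monochromatic lines, Kam\v{c}ev and Spiegel~\cite{KS} draw attention to the gap
\[ r^{c\log r}\le \HJ(3,r)\le 2^{2^{Cr}}. \]
The lower bound comes from Behrend's construction and the upper bound is due to Conlon~\cite{Co}. Mouhib~\cite{Mo} recently sharpened the latter to $r^{2^r}$, and records as open whether a less than doubly exponential bound holds.

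The gap is wider for the density version of the theorem, due to Furstenberg and Katznelson~\cite{FK}. There are line-free subsets of $[3]^n$ of density $\exp(-O(\sqrt{\log n}))$, see~\cite{Po1}. Polymath~\cite{Po2} proved the upper bound $O((\log^*n)^{-1/2})$, which Bhangale, Khot, Liu and Minzer~\cite{BKLM} improved to $(\log\log\log\log n)^{-c}$. We show that in both problems the lower bound has the right shape.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for $0<\delta\le1/3$ and $n\ge\exp((\log1/\delta)^C)$, every subset of $[3]^n$ of density at least $\delta$ contains a combinatorial line. In particular, $\HJ(3,r)\le\exp((\log r)^C)$ for $r\ge3$.
\end{theorem}

A quasipolynomial loss can be iterated without building a tower. This gives what appears to be the first bound of fixed tower height for four letters.

\begin{theorem}\label{thm:four}
We have $\HJ(4,r)\le\exp\exp\exp(O(r))$.
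\end{theorem}

Both results follow from a counting statement. The \emph{equal-slices measure} $\nu_m$ on $[m]^n$ picks positive integers with $n_1+\dots+n_m=n$ uniformly, and then a uniform word with these letter counts. For $A\subset[3]^n$, let $\Lin(A)$ be the $\nu_4$--measure of the set of lines contained in $A$, with $\star$ as the fourth letter.

\begin{theorem}\label{thm:count}
There is a constant $C$ such that, for $0<\delta\le1/3$ and $n\ge\exp((\log1/\delta)^C)$, every $A\subset[3]^n$ with $\nu_3(A)\ge\delta$ satisfies $\Lin(A)\ge\exp(-(\log1/\delta)^C)$.
\end{theorem}

The closest earlier work is the quasipolynomial corners theorem of Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS}. Over the integers it corresponds to the case in which membership in $A$ depends only on the letter counts. We take from that paper the plan of placing $A$ in a container cut out by three functions, one of them much denser than the others, and the idea of relative sifting. These build on the work of Kelley and Meka~\cite{KM} and of Kelley, Lovett and Meka~\cite{KLM}.

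The difficulty is that $[3]^n$ has no translations preserving lines. The usual substitute, passing to a subspace, replaces $n$ by at best $n^c$, and we cannot afford this at each density increment. Our main new ingredient, Proposition~\ref{prop:group}, says that adding a random set of \emph{linear} size acts on a function, as far as rectangles can detect, through a small finite abelian group. It is related to the inverse theorem for the swap norm in~\cite{CSP}, but it has polynomial bounds and gives an approximation rather than a correlation. The second new ingredient is an extremal choice of the container. The local excess of $A$ in an extremal container is automatically pseudorandom, so no iterative pseudorandomisation is needed.

\medskip\noindent{\bf Outline.} Section~\ref{sec:proof} begins with facts about random sets. We then carry out the reduction to a finite group, use it to transfer the Kelley--Meka argument to the cube, and prove a counting lemma for graphs. After that we choose the container, count lines and deduce the theorems. Section~\ref{sec:remarks} collects consequences and questions.

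\section{Proof of Theorems~\ref{thm:main}--\ref{thm:count}}\label{sec:proof}

Fix a sufficiently small absolute constant $\eps>0$ and integer constants $1/\eps\ll C_1\ll C_2\ll C_3\ll C_4$. For a sufficiently large integer $L$, put
\[ R=L^{17},\quad \gamma=e^{-L^{17}},\quad d=L^{C_1},\quad \Lambda=\exp(L^{C_2}),\quad Q=\exp(L^{C_3}),\quad P=\lceil\exp(L^{C_4})\rceil \]
and $k_j=P^{2(R+1-j)}$. Until Subsection~\ref{sec:deduce} we let $n=P^2k_0$, and our aim is the following.

\begin{proposition}\label{prop:main}
If $A\subset[3]^n$ and $\nu_3(A)\ge2e^{-L}$, then $\Lin(A)>n^{-4R-4}$.
\end{proposition}

A quantity is \emph{moderate} if it is at most $e^{O(d)}$, \emph{small} if it is $O(\Lambda^{-c})$, and \emph{negligible} if it is $O(P^{-c})$, for some absolute $c>0$. Moderate multiples of small quantities are small, and negligible quantities stay negligible when multiplied by $Q^{O(1)}$. An event holds \emph{typically} if it fails with negligible probability. Two laws are \emph{close} if their total variation distance is small. We use Markov's inequality without comment. Implied constants may depend on $\eps$ unless stated otherwise.

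\subsection{Random sets at separated scales}

A map $\theta$ from subsets of a set to an abelian group is \emph{additive} if $\theta(S)=\sum_{x\in S}\theta(\{x\})$. A \emph{Bohr norm of level $j\le R$} is a function
\[ N(S)=\sum_{i=1}^{dj}c_i\|\theta_i(S)\|, \]
where the $\theta_i$ are additive maps to $\mathbb R/\mathbb Z$ and $0\le c_i\le\Lambda^j$. Note that $|N(S\cup T)-N(S)|\le N(T)$ for disjoint $S,T$.

Fix $j$ and $N$. A random set has \emph{scale $i$}, where $0\le i\le R-j$, if its size is uniform among the integers in $(k_{j+i}/P,k_{j+i}]$. Higher scales thus mean much smaller sets. The \emph{weight} of a set $S$ of scale $i$ is $\exp(-\Lambda^iN(S))$.

A \emph{configuration} consists of boundedly many sets of prescribed scales in a ground set. They are disjoint, except where one is declared to lie inside another of lower scale. The ground set has at most $n$ and at least $(P-O(1))k$ elements, where $k$ is the largest size allowed for a member. The \emph{atoms} are the parts into which the sets cut the ground set. Under the \emph{plain} law the sizes are independent and the sets are uniform given their sizes. The \emph{weighted} law is the plain law multiplied by all the weights and normalised.

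\begin{lemma}\label{lem:mass}
For a plain set $S$ of any scale and any Bohr norm $N'$ of level at most $R$, we have $\E e^{-N'(S)}\ge1/Q$.
\end{lemma}
\begin{proof}
Cut the torus containing the values $(\theta_i(S))_i$ into $M\le(2dR\Lambda^R)^{dR}$ cubes of side at most $1/(dR\Lambda^R)$. Let $S_0\subset\dots\subset S_k$ be the initial segments of a random ordering of the ground set. For independent uniform $a,b$, the values at $S_a$ and $S_b$ share a cube with probability at least $1/M$, and then $N'(S_a\triangle S_b)\le1$. Apart from a mass of $O(1/P)$, the law of $S_a\triangle S_b$ is at most twice the law of $S$.
\end{proof}

Choosing the sets one at a time, we see that a weighted law is at most $Q^{O(1)}$ times the plain law. So events that are typical for the plain law are typical for the weighted law. Also, a weighted set $S$ of scale $i$ typically satisfies
\begin{equation}\label{eq:tail}\Lambda^iN(S)\le\Lambda^{1/2}.\end{equation}

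\begin{lemma}\label{lem:sample}
Partition a set of size at most $n$ uniformly into boundedly many parts of given sizes. Let $\bT$ be a bounded tuple of disjoint uniform subsets of prescribed parts, with given sizes, each an $O(1/P)$ fraction of its part. If $F$ is a function of the partition with at most $e^{O(\sqrt P)}$ values, then the law of $(F,\bT)$ is at negligible distance from the product of its marginals. In particular, for $|w|\le1$, the mean of $w(\bT)$ given the partition typically differs negligibly from $\E w(\bT)$.
\end{lemma}
\begin{proof}
Suppose first that $\bT$ is one set $T$, of size $\eta s$, in a part $X$ of size $s$. Let $\mu_p$ be the product measure with expected size $s$, which gives size $s$ probability at least $1/(n+1)$. Any law $\nu$ on $s$--sets therefore has relative entropy $D(\nu\|\mu_p)\le D(\nu\|\text{uniform})+\log(n+1)$.

Keep each element independently with probability $\eta$. By Shearer's inequality, the resulting law has relative entropy at most $\eta D(\nu\|\mu_p)$ with respect to $\mu_{\eta p}$. At least $\eta s$ elements are kept with probability at least $1/2$. By the chain rule and data processing, a random subset of size $\eta s$ thus has relative entropy at most $2\eta D(\nu\|\mu_p)$ with respect to the uniform law. Taking $\nu$ to be the law of $X$ given $F$ bounds the mutual information:
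\[ I(F;T)\le2\eta\big(H(F)+\log(n+1)\big)=O(P^{-1/2}). \]
The chain rule extends this to tuples, and Pinsker's inequality gives the first assertion. For the second, let $F$ be the sign of the difference in question.
\end{proof}

Applying the second assertion to a weight shows that deleting an innermost set from a configuration changes the weighted law of the others negligibly. We will therefore add and delete sets freely.

\begin{lemma}\label{lem:absorb}
Let $\bS$ be a weighted configuration in $X$, with highest scale $i$ and largest allowed size $k$. Let $F$ be a function of tuples of sets with at most $e^{O(\sqrt P)}$ values. Let $\bT$ be a uniform bounded tuple of disjoint subsets of $X$ of given sizes $O(k)$, and draw $\bS^*$ like $\bS$, but in $X\setminus\bigcup\bT$. A typical $\bT$ has the following properties.
\begin{enumerate}
\item[(i)] The laws of $F(\bS^*)$ and $F(\bS)$ are at negligible distance.
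\item[(ii)] Obtain $\bS'$ from $\bS^*$ by adding the sets of $\bT$ to prescribed atoms. If each $T\in\bT$ has $|T|=O(k_{j+i+1})$ and $\Lambda^iN(T)=O(\Lambda^{-1/2})$, then the laws of $F(\bS')$ and $F(\bS)$ are close.
\end{enumerate}
\end{lemma}
\begin{proof}
For plain laws, both statements hold with negligible error by Lemma~\ref{lem:sample}. For (ii) we use that the size vectors of $\bS'$ and $\bS$ have laws at distance $O(1/P)$, and that, given all sizes, the sets of $\bT$ are uniform subsets of atoms of $\bS'$.

Now append to $F$ the total weight of its argument, rounded to a multiple of $1/P$. By Lemma~\ref{lem:mass}, both statements survive multiplication by that weight and normalisation. This proves (i). In (ii) we have used the weight of $\bS'$ instead of that of $\bS^*$, but their ratio is $1+O(\Lambda^{-1/2})$.
\end{proof}

In (ii) we say that $\bT$ is \emph{absorbed}. In every application, $\bT$ is uniform under the plain law once $X$, $F$ and the sizes are given, so the conclusions are also typical for weighted laws. We only absorb atoms of sets of higher scale, and these typically meet the condition on $N$ by~\eqref{eq:tail}. Taking $F$ to be an indicator shows that \emph{absorbing sets of higher scale turns the weighted law of a configuration into a close law}. Real-valued $F$ of moderate size are handled by rounding.

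The next lemma removes the dependence of test functions on a random split. Its proof is a sampling argument in the manner of~\cite{GGR}. Split a set $K$ uniformly into parts $I,J$ of given sizes at least $Pk$, where $k=k_{j+i}$. Let $\Phi(T,T',a,b)\in[-1,1]$ be defined for disjoint $T,T'\subset K$ and be affine in each of $a,b\in[0,1]$. Put
\[ V(I,J)=\max_{0\le u,v\le1}\E\,\Phi(T,T',u(T),v(T')), \]
with $T\subset I$ and $T'\subset J$ plain of scale $i$. Define $V(K')$ in the same way with disjoint plain $T,T'\subset K'$.

\begin{lemma}\label{lem:glue}
There is a random $K'\subset K$, with permutation-invariant law and $|K'|\ge Pk$, such that $\E V(I,J)_+\le\E V(K')_+$ up to a negligible error.
\end{lemma}
\begin{proof}
Let $u,v$ be $\{0,1\}$--valued and attain $V(I,J)$. Put $s=\lceil\sqrt P\rceil$, draw independent plain sets $T_1,\dots,T_s\subset I$ and $T'_1,\dots,T'_s\subset J$, and let $I',J'$ be what remains of $I,J$. For a fixed bounded function of $T$, its mean over $T\subset I$, its mean over $T\subset I'$ and its average over the samples typically differ negligibly, by Lemma~\ref{lem:sample} and Chebyshev's inequality. The same holds in $J$.

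Let $\tilde u(T)\in\{0,1\}$ maximise $\sum_l\Phi(T,T'_l,\cdot,v(T'_l))$, and then let $\tilde v(T')\in\{0,1\}$ maximise $\sum_l\Phi(T_l,T',\tilde u(T_l),\cdot)$, choosing $0$ in case of a tie. Apply the previous observation first for each fixed $T$ and then for each fixed $T'$. The expected value drops negligibly as we pass from $(u,v)$ on $(I,J)$ to $(\tilde u,v)$ on $(I,J')$, and then to $(\tilde u,\tilde v)$ on $(I',J')$.

Condition on the samples. Then $(I',J')$ is a uniform split of the fixed set $K'=I'\cup J'$. The functions $\tilde u,\tilde v$ make sense on all subsets of $K'$. Together with the event $V(I,J)>0$, they are determined by $2s+1$ bits depending on the split. By Lemma~\ref{lem:sample}, these bits are independent of $(T,T')$ up to a negligible error.
\end{proof}

\subsection{The reduction to a finite group}

Consider a configuration in a ground set $\Omega$ consisting of $S$ of scale $0$, of $I,J$ of scale $1$, and of $T\subset I$ and $T'\subset J$ of scale $2$. Fix either of the two conventions $(\hat T,\hat T')=(T,T')$ and $(\hat T,\hat T')=(I\setminus T,J\setminus T')$. Given a function $f$ on subsets of $\Omega$, define the kernels
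\[ B_Z(T,T')=f(S\cup\hat T\cup\hat T'\cup Z). \]
In this subsection all laws are plain, and $B_Z$ is regarded as an operator between the $L^2$ spaces of $T'$ and $T$.

We need the analysis by Soleimanifar and Wright~\cite{SW} of the product test of Harrow and Montanaro~\cite{HM}. A \emph{product function} on subsets of $K$ has the form $X\mapsto\prod_{x\in K}p_x(1_X(x))$.

\begin{lemma}[\cite{SW}]\label{lem:test}
Let $X,Y,E$ be independent uniform subsets of a finite set, and obtain $X',Y'$ by exchanging $X$ and $Y$ on $E$. If $u$ is complex-valued with $\E|u(X)|^2=1$, then
\[ \E\,u(X)u(Y)\overline{u(X')u(Y')}\le\tfrac23+\tfrac13\max_p|\E u(X)\overline{p(X)}|^4, \]
where $p$ ranges over product functions with $\E|p(X)|^2=1$.
\end{lemma}

\begin{proposition}\label{prop:group}
Let $0\le f\le1$, and let $K$ be a uniform set disjoint from $S,I,J$ with a given size in $[k_{j+3}/P,2k_{j+3}]$. For typical $(S,I,J,K)$ there are an abelian group $\mathbb G$ of order at most $e^{\sqrt P}$, an additive map $\Theta:2^K\to\mathbb G$ and operators $(\tilde B_y)_{y\in\mathbb G}$ such that $\E\|B_Z-\tilde B_{\Theta(Z)}\|_{\rm op}$ is negligible for $Z\subset K$ of scale $4$.
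\end{proposition}
\begin{proof}
{\bf Step 1: products depend only on differences.} Let $Z_1,\dots,Z_4\subset K$ have any permutation-invariant joint law with $1_{Z_1}+1_{Z_3}=1_{Z_2}+1_{Z_4}$. We claim that
\[ \E\tr(B_{Z_1}B_{Z_2}^*B_{Z_3}B_{Z_4}^*), \]
averaged also over $S,I,J,K$, is independent of that law up to $O(1/P)$.

Expanding the trace gives the mean of a product of four values of $f$, involving two independent copies of each of $T$ and $T'$. An element of $\Omega$ belongs to the four arguments according to one of the patterns
\[ 1111,\quad1001,\quad0110,\quad1100,\quad0011,\quad0000. \]
By symmetry, the mean depends only on the law of the numbers of elements with the first five patterns. The $Z_i$ shift these numbers by at most $|K|$. With $k=k_{j+2}$, it thus suffices to show that, without the $Z_i$, this law is within $O(1/P)$ of uniform on $[0,k_j]\times[0,k]^4$.

The first number is taken care of by $|S|$. For the next two, generate the copies of $T$ as initial segments of lengths $a,b$ of two random orderings of $I$, and let $o(a,b)$ be their overlap. Put $o^*=o(k,k)$, so that $\E o^*\le k/P$. For $x,y\le k-o^*$, the monotone map $t\mapsto o(x+t,y+t)$ of $\{0,\dots,o^*\}$ has a fixed point. Hence $(a,b)\mapsto(a-o(a,b),b-o(a,b))$ maps $[0,k]^2$ onto a set containing $[0,k-o^*]^2$. The same argument applies in $J$, and the claim follows.

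Expanding squares, we obtain in the Hilbert--Schmidt norm
\begin{equation}\label{eq:diff}
\E\|B_ZB_Y^*-B_{Z'}B_{Y'}^*\|^2+\E\|B_Y^*B_Z-B_{Y'}^*B_{Z'}\|^2=O(1/P)
\end{equation}
for any permutation-invariant law with $1_Z-1_Y=1_{Z'}-1_{Y'}$. We will use boundedly many such laws. Fix a typical $(S,I,J,K)$, for which all these instances hold with error $O(P^{-1/2})$.

\smallskip\noindent{\bf Step 2: an approximate representation.} Let $\eta=P^{-c_0}$, with $c_0>0$ chosen at the end. Write $\approx$ when the expected norm of the difference is at most $\eta^{-O(1)}P^{-c}$, with constants independent of $c_0$.

The operator $\rho=B_\emptyset B_\emptyset^*$ has trace at most $1$, so its spectrum has a gap of length $\eta^2/2$ in $[\eta,2\eta]$. Let $\Pi$ project onto the eigenvectors above the gap. Its rank $D$ is at most $1/\eta$. Since $B_ZB_Z^*\approx\rho$, we have $\E\|(1-\Pi)B_Z\|_{\rm op}=O(\sqrt\eta)$ for small $c_0$, so we may assume $D\ge1$. By~\eqref{eq:diff},
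\[ B_ZB_\emptyset^*\rho\approx B_ZB_Z^*B_ZB_\emptyset^*\approx\rho B_ZB_\emptyset^*. \]
Because of the gap, $B_ZB_\emptyset^*$ also approximately commutes with $\Pi$. Define $U_Z=\rho^{-1}\Pi B_ZB_\emptyset^*\Pi$ on the range of $\Pi$. Then $U_ZU_Z^*\approx\rho^{-1}\Pi(B_ZB_Z^*)^2\Pi\rho^{-1}\approx\Pi$, and for disjoint $Z,Y$,
\[ U_Z\Pi B_Y\approx\rho^{-1}\Pi B_ZB_\emptyset^*B_Y\approx\rho^{-1}\Pi B_ZB_Z^*B_{Z\cup Y}\approx\Pi B_{Z\cup Y}. \]
Replace $U_Z$ by a nearest unitary. As $\Pi B_\emptyset$ has a right inverse of norm at most $\eta^{-1/2}$, we get
\begin{equation}\label{eq:rep}
\Pi B_Z\approx U_Z\Pi B_\emptyset\qquad\text{and}\qquad U_ZU_Y\approx U_{Z\cup Y}.
\end{equation}
Splitting into $Z\setminus Y$, $Z\cap Y$ and $Y\setminus Z$ shows that $U_ZU_Y\approx U_YU_Z$ even when $Z$ and $Y$ overlap.

\smallskip\noindent{\bf Step 3: joint eigenvectors.} Let $\pi$ be the average of three laws on subsets of $K$: the product laws of densities $1/2$ and $1/4$, and the law of scale $4$. Put $\Phi(e)=\E_{Z\sim\pi}|\langle U_Ze,e\rangle|^2/\|e\|^2$ and $\Phi(0)=0$. Among all decompositions $\Pi=\sum_iw_ie_ie_i^*$ with $w_i>0$ and unit vectors $e_i$, choose one maximising $\sum_iw_i\Phi(e_i)$. By Carath\'eodory's theorem there is one with at most $D^2+1$ terms.

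Let $Y\sim\pi$ be independent of $Z$, and let $\omega$ be a uniform fourth root of unity. Replacing each $e=e_i$ by $e'=(1+\omega U_Y)e/\sqrt2$ gives, on averaging and rescaling, another decomposition of $\Pi$. Put $u(Z)=\langle U_Ze,e\rangle$, $r_Z=U_Ze-u(Z)e$ and $s=\langle(U_Z-u(Z))e',e'\rangle$. Since $\|e'\|^2\le2$,
\[ |\langle U_Ze',e'\rangle|^2/\|e'\|^2\ge|u(Z)|^2\|e'\|^2+2\operatorname{Re}\big(\overline{u(Z)}s\big)+|s|^2/2. \]
Here $\E_\omega\|e'\|^2=1$, and $\E_\omega s\approx0$ by commutativity. The coefficient of $\bar\omega$ in $s$ is $\langle r_Z,r_Y\rangle/2$, and in dimension $D$ we have $\E|\langle r_Z,r_Y\rangle|^2\ge(\E\|r_Z\|^2)^2/D$. So $\Phi$ gains at least $(\E\|r_Z\|^2)^2/(8D)$ on average, up to an error $\approx0$.

Discard the terms with $w_i<\eta^3$, whose total weight is $O(\eta)$. By maximality, each remaining $e$ satisfies $U_Ze\approx u(Z)e$ for $Z\sim\pi$.

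\smallskip\noindent{\bf Step 4: the eigenvalues are characters.} Fix such an $e$. If $Z$ has one of the three laws and $Y$ is disjoint from it, then $|u(Z)|\approx1$ and $u(Y\cup Z)\approx u(Y)u(Z)$ by~\eqref{eq:rep}. In the notation of Lemma~\ref{lem:test}, splitting the sets along $E$ gives $u(X)u(Y)\approx u(X')u(Y')$. Hence $u(X)\approx p(X)$ for a product function $p$ and uniform $X$. As $|u(X)|\approx1$, we may replace $p$ by its phase. This gives an additive $\theta:2^K\to\mathbb R/\mathbb Z$ such that $v(X)=u(X)e^{-2\pi i\theta(X)}$ is approximately a constant of modulus $1$.

Let $Z,Z'$ be disjoint sets of scale $4$ and of equal size. Choose $Y$ disjoint from both, of size $\operatorname{Bin}(|K|,1/2)-|Z|$, which is possible with probability $1-O(1/P)$. Both $Y\cup Z$ and $Y\cup Z'$ are uniform up to this error, so $v(Y)v(Z)$ and $v(Y)v(Z')$ are approximately the same constant. Therefore $v(Z)\approx v(Z')$. Comparing with a third set disjoint from both extends this to $Z,Z'$ that are independent given their common size. So $v(Z)$ is approximately a function of $|Z|$.

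For each $e_i$, round the values of its $\theta$ on singletons to multiples of $n^{-2}$. Let $\Theta(Z)\in\mathbb Z_{n^2}^{D^2+2}$ record these maps and $|Z|$. We have shown that $B_Z$ is a function of $\Theta(Z)$ up to an expected error $O(\sqrt\eta)+\eta^{-O(1)}P^{-c}$ in operator norm. It remains to take $c_0$ small enough.
\end{proof}

\subsection{Spread functions}

The next lemma is the argument of Kelley and Meka~\cite{KM}, in a form that needs only approximately invariant measures. It combines sifting with the almost-periodicity of Croot and Sisask~\cite{CS} and with Chang's lemma~\cite{Ch}, used as in Sanders~\cite{Sa}.

\begin{lemma}\label{lem:KM}
There is $C=C(\eps)$ such that the following holds for $b\ge2$ and $\zeta=\exp(-b^C)$. Let $y_1,\dots,y_4$ be independent elements of a finite abelian group with laws $\pi_1,\dots,\pi_4$. Say that $t$ \emph{fixes} $\pi_i$ if translation by $t$ moves $\pi_i$ by at most $\zeta$ in total variation. Suppose that $y_l$ fixes $\pi_i$ with probability at least $1-\zeta$ whenever $i<l$, and that
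\[ \E\,(h(y_1+y_2)-\beta)u(y_1)v(y_2)\ge e^{-b}, \]
where $0\le h\le e^b$, $0\le u,v\le1$ and $1\le\beta\le2$. Then there are a set $\Gamma$ of at most $b^C$ characters and a function $0\le\omega\le2e^{2b}$ with $\E\omega(y_1)=1$ such that
\[ \E\,\omega(y_1)h(y_1+w)\ge\beta-\eps \]
for every $w$ that fixes all four laws and satisfies $|\chi(w)-1|\le\zeta$ for all $\chi\in\Gamma$.
\end{lemma}
\begin{proof}
The changes of variable below cause errors of at most $\exp(b^{O(1)})\zeta^{1/b^{O(1)}}$. These are harmless for large $C$, and we suppress them. Put $\eta=\eps/20$, $\bar u=u/\E u\le e^{2b}$ and $c(t)=\E\bar u(y_1)h(y_1+t)$. Then $c(y_2)\ge\beta$ with probability at least $e^{-2b}$. Let $E=\{c\ge\beta-\eta\}$. For some $p=O(b)$,
\[ \E\,(c(y_2)/\beta)^p(1_E(y_2)-1+\eta)\ge\eta e^{-2b}-(1-\eta/2)^p\ge\eta e^{-2b}/2. \]
Replace $y_2$ by $y_2-y_3$ and write $c(y_2-y_3)$ as $\E_{y_1}\bar u(y_1+y_3)h(y_1+y_2)$. Expanding the power and fixing the $p$ copies of $y_1$ suitably, we find nonnegative functions $a(y_2),a'(y_3)$ of mean $1$, bounded by some $\Delta=e^{O(b^2)}$, such that
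\[ \phi(t)=\E\,a(y_2)F(y_2+t),\qquad\text{where }F(x)=\E\,a'(y_3)1_E(x-y_3), \]
satisfies $\phi(0)\ge1-\eta$.

Let $r=\lceil\log(\Delta/\eta)\rceil$. Call $(x_1,\dots,x_k)$ \emph{good} if $k^{-1}\sum_i1_E(\cdot-x_i)$ is within $\eta/(10r)$ of $F$ in $L^r(\pi_2)$. For some $k=O(r^3)$, Hoeffding's inequality shows that at least half of the tuples drawn from $(a'\pi_3)^k$ are good. Their $\pi_3^k$--measure is therefore at least $\Delta^{-k}/2$. By averaging, there are a tuple and a set $\mathcal T$ with $\pi_4(\mathcal T)\ge\Delta^{-k}/4$ such that each $t\in\mathcal T$ fixes $\pi_1,\pi_2$ and makes $(x_i+t)_i$ good. Translation by an element of $\mathcal T-\mathcal T$ then moves $F$ by at most $\eta/(5r)$. Let $s=\sum_{i\le r}(t_i-t'_i)$, with all terms drawn independently from $\pi_4$ conditioned on $\mathcal T$. By H\"older's inequality, $|\phi(s)-\phi(0)|\le\Delta^{1/r}\eta/5\le\eta$.

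At the points $s$ and $s+w$ we may replace $\phi(t)$ by $\sum_xa(x)\sqrt{\pi_2(x)}\,F(x+t)\sqrt{\pi_2(x+t)}$. By Parseval's identity, this is $\sum_\chi c_\chi\chi(t)$ with $\sum|c_\chi|\le\Delta$. Let $\Sigma$ be the set of characters whose mean on $\mathcal T$ has modulus at least $1/2$. Then
\begin{equation}\label{eq:spec}
|\E\phi(s+w)-\E\phi(s)|\le2\Delta4^{-r}+\Delta\max_{\chi\in\Sigma}|\chi(w)-1|.
\end{equation}

Let $D=\lceil17\log(8\Delta^k)\rceil$, and call a character $\psi$ \emph{large} if $|\E\psi(y_4)|\ge3^{-D}$. Take a maximal $\Gamma\subset\Sigma$ such that no product of its elements with exponents in $\{0,\pm1\}$, not all zero, is large. If $\Gamma$ had $D$ elements, consider the product of $1+\frac14\operatorname{Re}(z_\chi\chi)$ over them, with suitable phases $z_\chi$. It would have $\pi_4$--mean at most $2$, while its logarithm would have mean at least $D/16$ on $\mathcal T$. This contradicts Jensen's inequality, so $|\Gamma|<D$.

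Every $\chi\in\Sigma$ is a product of a large character and fewer than $D$ elements of $\Gamma^{\pm1}$. Since $w$ fixes $\pi_4$, a large $\psi$ has $|\psi(w)-1|\le2\cdot3^D\zeta$. So~\eqref{eq:spec} gives $\E\phi(s+w)\ge1-5\eta$, and hence
\[ \E\,a(y_2)a'(y_3)c(y_2-y_3+s+w)\ge\beta-11\eta. \]
Take $\omega(y)=\E\,a(y_2)a'(y_3)\bar u(y-y_2+y_3-s)$, normalised to have mean exactly $1$.
\end{proof}

From now on laws are weighted unless stated otherwise. A \emph{refinement} of $N$ is a norm $N'=\Lambda^8N+\Lambda\sum_{i\le d}\|\theta_i\|$ with additive $\theta_i$. It has level $j+8$. By Lemma~\ref{lem:mass}, typical events for sets of scale $8$ stay typical when their weight is changed to $e^{-N'}$.

Call $f:2^\Omega\to[0,e^{L^8}]$ \emph{spread} if typical disjoint sets $S,K$ of scales $0,3$ have the following property. For every refinement $N'$, the mean of $f(S\cup Z)$ over $Z\subset K$ of scale $8$ with weight $e^{-N'(Z)}$ is at most $1+2\eps$.

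\begin{proposition}\label{prop:upper}
Let $f$ be spread. With probability at least $1-\gamma$ over $(S,I,J)$, all $0\le u,v\le1$ satisfy
\begin{equation}\label{eq:upper}
\E_{T,T'}f(S\cup\hat T\cup\hat T')u(T)v(T')\le(1+5\eps)\E u\,\E v+\gamma.
\end{equation}
\end{proposition}
\begin{proof}
Suppose not, and put $\beta=1+5\eps$. Then $\E(B_\emptyset-\beta)uv\ge\gamma^2$ for some $u,v$ depending on $(S,I,J)$. Add sets $K_1,K_2$ of scale $3$, and $Z_1\subset K_1$ and $Z_2\subset K_2$ of scales $4$ and $5$. Absorb $K_1$ into $I$ and $K_2$ into $J$, in such a way that $\hat T$ gains exactly $Z_1$ and $\hat T'$ gains exactly $Z_2$. We obtain
\begin{equation}\label{eq:excess}
\E\,(B_{Z_1\cup Z_2}(T,T')-\beta)\,u(T,Z_1)\,v(T',Z_2)\ge\gamma^2/2,
\end{equation}
where $u,v$ now depend on $\mathbf E=(S,I,J,K_1,K_2)$. Given $\mathbf E$, the sets $T,T',Z_1,Z_2$ are independent. Let $Z_3,Z_4,Z_5$ be further independent subsets of $K_2$, of scales $6,7,8$.

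Apply Proposition~\ref{prop:group} to $e^{-L^8}f$ with $K=K_1\cup K_2$, and rescale. Let $\pi_i$ be the law of $y_i=\Theta(Z_i)$ given $\mathbf E$. For $i<l$, a typical $y_l$ translates $\pi_i$ to a close law. This follows by combining the two parts of Lemma~\ref{lem:absorb} for $F=\Theta$ and $\bT=(Z_l)$, with $X=K_1\cup Z_l$ if $i=1$ and $X=K_2$ otherwise. Write $h(Z)=B_Z(T,T')$, rounded to a multiple of $1/P$. The same argument shows that, for typical $(\mathbf E,T,T',Z_5)$,
\begin{equation}\label{eq:pair}
(\Theta,h)(Z_1\cup Z_5)\ \text{ and }\ (\Theta,h)(Z_1)\ \text{ have close laws.}
\end{equation}

Let $\bar B_y=\E[B_{Z_1}\mid\mathbf E,y_1=y]$, or $0$ where this is undefined. Measure kernels by the weighted cut norm $\max_{0\le u,v\le1}|\E Buv|$, which is at most $Q^2$ times the plain operator norm. Under the plain law, both $Z_1$ and $Z_1\cup Z_2$ are subsets of $K$ of scale $4$, up to a negligible error. So $B_{Z_1\cup Z_2}-\tilde B_{y_1+y_2}$ is typically negligible, and by convexity so is $\bar B_{y_1}-\tilde B_{y_1}$. Since $y_1+y_2$ and $y_1$ have close laws, $B_{Z_1\cup Z_2}-\bar B_{y_1+y_2}$ is negligible except with small probability. It is always moderate, so we may substitute $\bar B_{y_1+y_2}$ in~\eqref{eq:excess} at a small cost.

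Replace $u$ and $v$ by their conditional means given $y_1$ and $y_2$. With probability at least $\gamma^3$, the triple $(\mathbf E,T,T')$ is typical and $\bar h(y)=\bar B_y(T,T')$ satisfies the hypotheses of Lemma~\ref{lem:KM} with $e^{-b}=\gamma^3$. Take $\Gamma$ and $\omega$ from that lemma. As $d\ge b^C$, the phases of the functions $\chi\circ\Theta$, $\chi\in\Gamma$, define a refinement $N'$. Give $Z_5$ the weight $e^{-N'}$. Typically $N'(Z_5)\le\Lambda^{1/2}$, and $w=y_5$ meets the conditions of the lemma. By~\eqref{eq:pair}, up to small errors,
\[ \E_{Z_1}\omega(y_1)h(Z_1\cup Z_5)=\E\,\omega(y_1-w)\bar h(y_1)=\E\,\omega(y_1)\bar h(y_1+w)\ge1+4\eps. \]
Hence, with probability at least $\gamma^7$ over $Z_1$, the set $S^*=S\cup\hat T\cup\hat T'\cup Z_1$ satisfies $\E_{Z_5}f(S^*\cup Z_5)>1+2\eps$. By absorption in $\Omega\setminus K_2$, the laws of $(S^*,K_2)$ and $(S,K_2)$ are close. As $\gamma^{10}$ is not small, $f$ is not spread.
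\end{proof}

\subsection{A counting lemma for graphs}

The following lemma combines a version of the relative sifting of~\cite{JLLOS} with the positivity argument of~\cite{KLM}. Its implied constants are absolute.

\begin{lemma}\label{lem:graph}
For every sufficiently small $\eta>0$ there is $C$ such that the following holds for $B\ge\Delta\ge3$ and even $q\ge\log\Delta$. Let $X_1,X_2,Y$ be finite probability spaces, and let $M_i:X_i\times Y\to[0,B]$ have mean at least $1-\eta$. Suppose that, for $i=1,2$ and all $0\le u(x),w(y)\le1$,
\begin{align}
\E M_iuw&\le\Delta\,\E u\,\E w+B^{-Cq\log\Delta},\label{eq:ga}\\
\E M_iuw&\le(1+\eta)\E u\,\E w+\Delta^{-C\log\Delta}\,\E u+\Delta^{-Cq}.\label{eq:gb}
\end{align}
Then there are $E_i\subset X_i$ of measure $1-O(\sqrt\eta)$ such that $\E_yM_1(x_1,y)M_2(x_2,y)\ge1-O(\sqrt\eta)$ on $E_1\times E_2$, outside a set of measure $2^{-q}$.
\end{lemma}
\begin{proof}
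Let $M$ be either kernel. By~\eqref{eq:gb} with $w=1$, the rows of mean at least $1-\sqrt\eta$ form a set $E_i$ of measure at least $1-3\sqrt\eta$. Restrict to these rows and scale each to have mean $1$. The hypotheses persist with some $\eta'=O(\sqrt\eta)$ in place of $\eta$, and with $\Delta$, $B$ and the error terms doubled. We keep the names $\Delta$ and $B$.

Put $D(x,x')=\E_yM(x,y)M(x',y)\le B$, $p=\lceil q/\eta'\rceil$ and $\xi=(2\Delta)^{-p}$. Taking $w=M(x',\cdot)/B$ in~\eqref{eq:ga} gives $\Pr[D>2\Delta]\le B^{-p}$. We claim that $\Pr[D>1+6\eta']\le2\xi$.

Suppose not. Then there is a set $X'$ of measure at least $\xi$ on which $U(x')=\{x:D(x,x')>1+6\eta'\}$ has measure at least $\xi$. Let $J(x',y)$ be the mean of $M(\cdot,y)$ on $U(x')$ for $x'\in X'$, and $0$ otherwise. Put $s=\lceil\log(4\Delta)/\eta'\rceil$. The function $(\xi J/B)^s$ is an average of products $u(x')w(y)$ with $0\le u,w\le1$. Jensen's inequality and~\eqref{eq:ga} therefore give
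\[ \Pr[X'](1+6\eta')^s\le\E MJ^s\le\Delta\,\E J^s+\xi. \]
For $x'\in X'$, the two hypotheses with $u=1_{U(x')}$ give $\Pr_y[J>2\Delta]\le B^{-s}$ and $\Pr_y[J>1+2\eta']\le(2\Delta)^{-s}$. So $\E_yJ^s\le3(1+2\eta')^s$, and $(1+6\eta')^s\le4\Delta(1+2\eta')^s$. This contradicts the choice of $s$.

It follows that $\E D^p\le4(1+6\eta')^p$. As $D-1$ is the Gram kernel of the rows of $M-1$, all its moments are nonnegative. Thus $\binom pq\E(D-1)^q\le\E D^p$, which gives $\|D-1\|_q=O(\eta')$. Expanding the $q$th power and applying Cauchy--Schwarz,
\[ \|\E_yM_1(\cdot,y)M_2(\cdot,y)-1\|_q^2\le\|D_1-1\|_q\|D_2-1\|_q=O(\eta'^2), \]
and Markov's inequality completes the proof.
\end{proof}

\subsection{The extremal container}

Suppose that $A$ is a counterexample to Proposition~\ref{prop:main}. A \emph{subcube} is obtained by fixing the letters outside some $\Omega\subset[n]$. A \emph{frame of level $j\le R$} is a subcube with $|\Omega|\ge Pk_j$, together with a Bohr norm of level $j$ on $\Omega$. Its measure $\mu$ is the law of the word with letters $1$ and $2$ on disjoint weighted sets $S_1,S_2\subset\Omega$ of scale $0$, and letter $3$ on the rest of $\Omega$. The frame is \emph{poor} if the restriction of $A$ to the subcube has $\Lin\le n^{4(j-R)}$.

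A permutation-invariant law on lines using all four symbols is at most $n^3\nu_4$. So, inside a poor frame, a random subcube whose plain law is permutation-invariant is typically poor at every higher level, whatever the norm. This applies to all random frames below.

Choose a uniform $\Omega$ of size $n/P$, fix the other letters according to $\nu_3$, and take $N=0$. For the same reason, this frame of level $0$ is typically poor. The average of its measure is within $O(1/P)$ of $\nu_3$, so some poor frame of level $0$ has $\mu(A)\ge e^{-L}$.

Let $F,G,H$ denote $[0,1]$--valued functions of the sets of positions of the letters $1,2,3$ respectively. The same convention applies to $F',G',H'$ and to $u,v,w$. Put
\begin{gather*}
\sigma=L^{-3},\qquad\kappa=L^{-6},\qquad\tau=L^{-14},\qquad\lambda=L^{-15},\\
a=\mu(1_AFGH),\qquad b=\mu(FGH),\qquad m=\mu(FG),\qquad h=\mu(H),\qquad\alpha=a/b.
\end{gather*}
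Choose a poor frame, of level $j$, and functions $F,G,H$ maximising
\[ \Psi=e^{-\lambda j}\,\alpha\,(b/m)^\sigma\,m^\kappa\,h^{-\tau}, \]
where $\Psi=0$ if $a=0$. Since $h\ge b$, we have $\Psi\le e^{-\lambda j}\alpha(b/m)^{\sigma/2}m^{\kappa/2}$. The maximum exists by compactness and is at least $e^{-L}$. Therefore
\[ \alpha\ge e^{-L},\qquad b/m\ge e^{-2L^4},\qquad m\ge e^{-2L^7},\qquad h\ge e^{-3L^7},\qquad j\le L^{16}. \]
All scales and weights now refer to this frame.

Given another measure $\mu'$ and functions $F',G',H'$, define $a',b',m',h'$ likewise, and put $x=b'/b$, $y=m'/m$ and $z=h'/h$. If $\mu'$ belongs to a poor frame of level at most $j+8$, then
\begin{equation}\label{eq:max}
a'/a\le e^{8\lambda}x^{1-\sigma}y^{\sigma-\kappa}z^\tau\le e^{\eps\kappa}x^{1-\sigma}y^{\sigma-\kappa}.
\end{equation}
The weighted AM--GM inequality gives two consequences that are linear in $\mu'$:
\begin{align}
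a'/a&\le(1-\sigma)x+(\sigma-\kappa)y+\kappa e^\eps,\label{eq:A}\\
a'/a&\le e^{3\eps}\big(x+e^{-\eps/\sigma}y+e^{-\eps/\kappa}\big).\label{eq:B}
\end{align}
Define the \emph{excess}
\[ \psi=FG(\phi-t),\qquad\text{where }\phi=H\Big(\frac{1_A}a-\frac{1-\sigma}b\Big)\text{ and }t=\frac{\sigma-\kappa}m. \]
Then $\mu(\psi)=\kappa$, and~\eqref{eq:A} says that $\mu'(\psi uv)\le\kappa e^\eps$. With $M=16/\eps^2$, let
\[ f_0=\kappa^{-1}\E[\psi\mid S_1]_+\qquad\text{and}\qquad f=\min\big(f_0,\,MF/\mu(F)\big), \]
where $f_0=0$ outside the support of $S_1$. Define $g$ in the same way from $S_2$ and $G$. We regard $f$ and $g$ also as functions of words, through the positions of $1$ and of $2$ in $\Omega$.

\begin{lemma}\label{lem:spread}
The functions $f$ and $g$ are spread and have $\mu$--mean at least $1-\eps$.
\end{lemma}
\begin{proof}
Clearly $f\le M/m\le e^{L^8}$. Let $u$ be the indicator of $f_0>0$. Add to $S_1,S_2$ a set $K$ of scale $3$ and disjoint $Z,Z'\subset K$ of scale $8$. Apply Lemma~\ref{lem:absorb}(ii) to $S_2$ in $X=\Omega\setminus(S_1\cup Z)$, with $Z'$ joining $S_2$ and $K\setminus(Z\cup Z')$ staying outside. Typically
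\[ f_0(S_1\cup Z)=\kappa^{-1}\E_{S_2}(\psi u)(S_1\cup Z,S_2\cup Z') \]
up to a small error, where $S_2$ avoids $S_1\cup K$. Fix a typical $(S_1,K)$, and average over $Z,Z'$ with the weights of any refinement. For fixed $S_2$, the right side becomes a mean over a frame of level $j+8$ with ground set $K$, which is typically poor. So the result is at most $e^\eps$ plus a small error, and $f$ is spread.

We have $1\le\mu(f_0)\le e^\eps$. Let $E=\{f_0>f\}$, so that $\mu(F1_E)\le e^\eps\mu(F)/M$. By Lemma~\ref{lem:absorb}(i), moderate functions of $S_1$ and of $S_2$ have negligible covariance. For the functions $F1_E,G,H$ and $\mu'=\mu$ we therefore have $y\le4/M$. Maximality gives
\[ a'/a\le x^{1-\sigma}y^{\sigma-2\kappa}(\sqrt y)^{2\kappa}\le(1-\sigma)x+(\sigma-\kappa)y+2\kappa\sqrt y. \]
Hence $\mu(f_01_E)=\mu(\psi1_E)/\kappa\le2\sqrt y\le\eps$. The proof for $g$ is the same.
\end{proof}

We can write $fg=W\cdot Fu_0\cdot Gv_0$, where $0\le u_0,v_0\le1$ and $W\le2M^2/m$. Suppose that a measure $\mu'$ satisfies $\mu'(\psi)\ge0$, and $\mu'(\psi uv)\le2\kappa$ for all $u,v$. The identity $uv=1-(1-u)-u(1-v)$ gives $\mu'(\psi uv)\ge-4\kappa$. As $4\kappa W\le\eps t$, it follows that
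\begin{equation}\label{eq:C}
\mu'(\phi fguv)\ge t\big(\mu'(fguv)-\eps\big)\qquad\text{for all }u,v.
\end{equation}
For $\mu'=\mu$ and $u=v=1$, this yields
\begin{equation}\label{eq:D}
\mu(1_AfgH)\ge(1-\sigma)\alpha\,\mu(fgH)+at/2.
\end{equation}

\subsection{A lower bound on the number of lines}

Add to $S_1,S_2$ sets $I_1,I_2,I_3$ of scale $1$ and sets $T_i\subset I_i$ of scale $2$. We call $(S_1,S_2,I_1,I_2,I_3)$ the \emph{box}. Given the box, the $T_i$ are independent. Starting from the word defined by $S_1,S_2$, form a line $\bell$ and a word $\bw$ by overwriting as follows.
\[
\begin{array}{c|cccccc}
 &T_1&I_1\setminus T_1&T_2&I_2\setminus T_2&T_3&I_3\setminus T_3\\\hline
\bell&1&\star&2&\star&3&\star\\
\bw&3&1&2&3&2&1
\end{array}
\]
By absorption, the laws of $\bell[1],\bell[2],\bell[3]$ and $\bw$ are all close to $\mu$. Let $\mu_i$ be the law of $\bell[i]$ given the box. Since $\bell[i]$ does not depend on $T_i$, lines in $A$ correspond to triangles in a tripartite graph. Similarly, $f(\bw)$, $g(\bw)$ and $H(\bw)$ do not depend on $T_2$, $T_1$ and $T_3$ respectively.

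\begin{lemma}\label{lem:face}
Fix the $i$th of the three functions $F',G',H'$. For a typical box, $\mu'=\mu_i$ satisfies~\eqref{eq:A} and~\eqref{eq:B} up to a small error, for all choices of the other two functions.
\end{lemma}
\begin{proof}
Let $\{i,p,q\}=[3]$, and condition on $S_1,S_2,I_i$, on $K=I_p\cup I_q$ and on $|I_p|$. The two free functions are functions of $T_p$ and of $T_q$. For $K'\subset K$, let $\mu_{K'}$ be the law of $\bell[i]$ when $T_p,T_q$ are instead disjoint weighted subsets of $K'$, the rest of $K$ still carrying the letter $i$.

Inside $K'$, absorb a set $K''$ of scale $3$ with disjoint subsets $Z_1,Z_2$ of scale $4$, so that $Z_1$, $Z_2$ and the rest of $K''$ receive the letters $1$, $2$ and $3$. This shows that $\mu_{K'}$ is close to a mixture of frames of level $j+4$, with ground set $K''$ and norm $\Lambda^4N$. For the random $K'$ of Lemma~\ref{lem:glue}, these frames are typically poor. So $\mu_{K'}$ typically satisfies both inequalities up to a small error.

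Write either inequality, including this error, as $\E\Phi\le0$. Multiply $\Phi$ by the weights of $T_p$ and $T_q$ and divide it by a moderate number, so that $|\Phi|\le1$ and the law is plain. Lemma~\ref{lem:glue} now gives the result.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\bv$ be one of the four words above, and suppose that exactly one of $T_i$ and $I_i\setminus T_i$ carries the letter $3$ in $\bv$. Then $\E\,|\E_{T_i}H(\bv)-h|\le\eps h$.
\end{lemma}
\begin{proof}
Add a set $K$ of scale $3$ with disjoint subsets $Z_1,Z_2$ of scale $4$. The word defined by $S_1,S_2$, the ground set $K$ and the norm $\Lambda^4N$ give a frame $\mu'$ of level $j+4$. It is typically poor and its average is close to $\mu$. So for the functions $F,G,H$, each of $a'/a,x,y,z$ has mean $1$ up to a small error. By~\eqref{eq:max}, typically
\[ a'/a\le e^{8\lambda}\big((1-\sigma)x+(\sigma-\kappa)y+2\tau\sqrt z+\kappa-2\tau\big). \]
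Taking means gives $\E\sqrt z\ge1-O(\lambda/\tau)$, and hence $\E|z-1|=O(L^{-1/2})$.

The quantity to be bounded is $\E\,\chi\cdot(H(\bv)-h)$, for a sign $\chi$ that does not depend on $T_i$. Absorb $K$ into $I_i$ so that $K\setminus(Z_1\cup Z_2)$ joins the atom with letter $3$ and $Z_1\cup Z_2$ joins the other. Then $\chi$ does not depend on $Z_1,Z_2$. Averaging $H$ over these two sets gives $\mu'(H)$ for the frame defined by $\bv$ and $K$. The law of this frame is close to the one just considered, so the result follows.
\end{proof}

Write $\bar f=\E_{T_1}f(S_1\cup T_1)$, $\bar g=\E_{T_2}g(S_2\cup T_2)$ and $\bar H=\mu_1(H)=\mu_2(H)$. Call the box \emph{regular} if
\begin{itemize}
\item the four kernels $f(\bell[1])$, $g(\bell[2])$, $f(\bw)$ and $g(\bw)$ satisfy~\eqref{eq:upper};
\item $\bar f,\bar g\le1+6\eps$;
\item Lemma~\ref{lem:face} holds for $i=1,2,3$ with the fixed functions $Fu_0$, $Gv_0$ and $H$.
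\end{itemize}
The box is regular with probability $1-O(\gamma)$. The first condition follows from Proposition~\ref{prop:upper} and Lemma~\ref{lem:spread}, after absorbing $I_i$ into $S_i$ in the case of $\bell[i]$. For the second, take $u=1$ in~\eqref{eq:upper}. This gives $\E_Tf(S\cup T'\cup T)\le1+6\eps$ for all but a $\gamma/\eps$ fraction of the $T'$, and we absorb $T'$ into $S$. All functions averaged below are at most $e^{O(L^8)}$, so irregular boxes can be ignored.

In the rest of this subsection, $o(1)$ denotes a quantity of modulus at most $C\eps^c$ with absolute $C,c>0$, and \emph{most} means all but an $o(1)$ fraction. A quantity that is at most $1+o(1)$ on regular boxes and has mean at least $1-o(1)$ equals $1+o(1)$ on most boxes. This applies to $\bar f$, to $\bar g$, and to the means of $f(\bw)$ and $g(\bw)$ given the box. By Lemma~\ref{lem:equi}, also $\bar H=(1+o(1))h$ on most boxes.

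\begin{lemma}\label{lem:container}
We have $\mu(fgH)=(1+o(1))h$.
\end{lemma}
\begin{proof}
On a regular box, $\mu_1(fgH)\le(1+5\eps)\bar g\bar H+\gamma e^{L^8}$. Averaging gives the upper bound.

On most boxes, Lemma~\ref{lem:graph} applies to the kernels $f(\bw)$ and $g(\bw)$, with $T_3$ as the shared variable, $\Delta=3$, $B=e^{L^8}$ and $q=6L^7$. It gives $\E_{T_3}f(\bw)g(\bw)\ge1-o(1)$ on $E_1\times E_2$, outside a set of measure $2^{-q}\le\eps h$. The event that the box is exceptional or $T_1\notin E_1$ has probability $o(1)$ and does not depend on $T_2$. By Lemma~\ref{lem:equi}, it contributes $o(1)h$ to $\E H(\bw)$. The same is true of the event $T_2\notin E_2$, and the lower bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By~\eqref{eq:D} and Lemma~\ref{lem:container}, we have $\mu(1_AfgH)\ge(1-o(1))\alpha h$ and $at\le4h$. The latter implies $b/m\le e^{2L}h$. On a regular box, apply~\eqref{eq:B} to $\mu_2$ and the functions $Fu_0u$, $Gv_0$, $Hw$. Multiply by $aW$, and bound the terms on the right using~\eqref{eq:upper} for $g(\bell[2])$. This gives
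\begin{equation}\label{eq:E}
\mu_2(1_AfgHuw)\le\alpha\Big((1+o(1))\E[fu]\,\E[Hw]+he^{-\eps L^3/2}\,\E[fu]+he^{-\eps L^6/2}\Big),
\end{equation}
where the means on the right are over $T_1$ and over $T_3$. The symmetric bound holds for $\mu_1$.

Take $u=w=1$ and compare with the mean over all boxes. It follows that $\mu_i(1_AfgH)\ge(1-o(1))\alpha h$ for $i=1,2$ on most boxes. Likewise, up to small errors, $\mu_3(\psi)$ has mean $\kappa$ and is at most $\kappa e^\eps$ on regular boxes. So $\mu_3(\psi)\ge0$ on most boxes, and then~\eqref{eq:C} holds for $\mu_3$.

Fix a regular box with all these properties. Reweight the laws of $T_1,T_2,T_3$ by $f/\bar f$, $g/\bar g$ and $H/\bar H$, and consider
\[ M_1(T_1,T_3)=\alpha^{-1}(1_Ag)(\bell[2]),\qquad M_2(T_2,T_3)=\alpha^{-1}(1_Af)(\bell[1]). \]
Both have mean at least $1-o(1)$. Take $\Delta=2e^L$, $B=e^{2L^8}$ and $q=6L^4$. Hypothesis~\eqref{eq:ga} allows an error $e^{-O(L^{13})}$ and follows from~\eqref{eq:upper}. Hypothesis~\eqref{eq:gb} allows errors $e^{-O(L^2)}$ and $e^{-O(L^5)}$ and follows from~\eqref{eq:E}. Let $E_1,E_2$ be given by Lemma~\ref{lem:graph}.

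Apply~\eqref{eq:C} to $\mu_3$ and the indicators of $E_1,E_2$. Since $\phi\le1_A/a$, the pairs in $E_1\times E_2$ with $\bell[3]\in A$ have reweighted measure at least $at/2\ge e^{-3L^4}\ge2\cdot2^{-q}$. At least half of them satisfy $\E_{T_3}M_1M_2\ge1/2$, and $M_1M_2>0$ forces $\bell[1],\bell[2]\in A$.

Undoing the reweighting and averaging over boxes, $\bell$ lies in $A$ with weighted probability at least $e^{-O(L^8)}$. Its plain probability is then at least $Q^{-O(1)}>1/n$. So the restriction of $A$ to the subcube has $\Lin>n^{-4}$, contradicting the fact that the frame is poor.
\end{proof}

\subsection{Deducing the theorems}\label{sec:deduce}

From now on $n$ is arbitrary.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take the least sufficiently large $L\ge\log(4/\delta)$, and let $n_0=\exp(L^{O(1)})$ be the dimension in Proposition~\ref{prop:main}. Cut a random ordering of $[n]$ at $n_0-1$ distinct uniformly chosen gaps. The words that are constant on each of the resulting blocks form a copy of $[3]^{n_0}$. As observed in~\cite{Po2}, a $\nu_m$--random word on the blocks is a $\nu_m$--random word on $[n]$. Indeed, the blocks are exchangeable, so choosing the word amounts to keeping $m-1$ of the cuts. With probability at least $\delta/2$, the set $A$ has $\nu_3$--measure at least $\delta/2$ in the copy. Hence $\Lin(A)\ge\frac\delta2n_0^{-4R-4}$.
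\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m\ge\delta^{-3}$ be a dimension of size $\exp((\log1/\delta)^{O(1)})$ in which Theorem~\ref{thm:count} applies with $\delta/2$. Overwriting a random coordinate of a uniform word by a prescribed letter changes its law by $O(n^{-1/2})$. Overwriting $m$ random coordinates by a $\nu_3$--random word therefore changes it by $O(m/\sqrt n)$. If $n$ is at least a large constant times $m^3$, then $A$ has $\nu_3$--measure at least $\delta/2$ in some subcube of dimension $m$, and so contains a line.
\end{proof}

The last deduction uses the colour elimination of Graham and Solymosi~\cite{GS}, which~\cite{JLLOS} applies to three-dimensional corners.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Consider an $r$--colouring of $[4]^n$, $r\ge2$, with no monochromatic line. Call a set $D$ \emph{closed} if $\bell[1],\bell[2],\bell[3]\in D$ implies $\bell[4]\in D$. This property passes to subcubes.

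Suppose that $D$ is closed and $\nu_4(D)\ge\delta$. Put a $\nu_3$--random word on $m=\lfloor\delta n/20\rfloor$ random coordinates and a $\nu_4$--random word on the rest. The resulting law is within $3m/(n-3)\le\delta/2$ of $\nu_4$. So in some subcube $[4]^m$ there is a monochromatic $A\subset D\cap[3]^m$ with $\nu_3(A)\ge\delta/(2r)$.

Let $D'$ consist of the words $\bell[4]$, where $\bell$ is a line of $[3]^m$ contained in $A$. Then $D'\subset D$, and $D'$ avoids the colour of $A$. It is also closed: for any line $\bell$ of $[4]^m$ and $i\le3$, changing every $4$ to $i$ turns $\bell[4]$ and $\bell[i]$ into the same word. By Theorem~\ref{thm:count}, $\nu_4(D')\ge\delta'=\exp(-(\log(2r/\delta))^C)$, provided that $m\ge1/\delta'$.

Start from $D=[4]^n$ and repeat this $r$ times. Throughout, $\log(1/\delta)\le\exp\exp(O(r))$, and each step divides the dimension by $O(1/\delta)$. For a suitable $n=\exp\exp\exp(O(r))$ we reach a nonempty set that avoids every colour, which is impossible.
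\end{proof}

\section{Remarks and Open Questions}\label{sec:remarks}

\subsection{Intervals}

Following~\cite{KS}, let $\mathcal I(m,r)$ be the least $q$ such that, for large $n$, every $r$--colouring of $[m]^n$ has a monochromatic line whose stars form at most $q$ intervals. Shelah's proof gives $\mathcal I(m,r)\le\HJ(m-1,r)$, see~\cite{KS}. Our theorems therefore imply
\[ \mathcal I(4,r)\le\exp((\log r)^{O(1)})\qquad\text{and}\qquad\mathcal I(5,r)\le\exp\exp\exp(O(r)). \]

\subsection{The exponent}

We have not tried to optimise the constant in Theorem~\ref{thm:main}, and the value given by the proof is large. The lower bounds show only that $C\ge2$.

\begin{question}
Is $\HJ(3,r)\le\exp((\log r)^{2+o(1)})$?
\end{question}

\subsection{Larger alphabets}

Our argument does not change the type of Shelah's bound as $m$ grows. The proof of Theorem~\ref{thm:four} works for any alphabet, however, so an analogue of Theorem~\ref{thm:count} for $m$ letters would give a triply exponential bound in $r$ for $m+1$ letters.

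\begin{question}
Is $\HJ(m,r)$ quasipolynomial in $r$ for every fixed $m$?
\end{question}

\end{document}
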